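\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
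\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{\textbf{The admissible Bernstein center in natural characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The center of the category of admissible mod $p$ representations of $\GL_2(\Qp)$ is built from Galois deformation rings. We show that this is exceptional. Let $G$ be a split group of simple type and semisimple rank $r$ over a $p$-adic field $F$ with large residue field, where either $F\neq\Qp$ or $r$ is large. Fix a central character. Then any two nonzero admissible mod $p$ representations which are injective on compact-mod-center open subgroups have an infinite dimensional $\Ext^r$. Each element of the center of the derived admissible category acts on all of them by one scalar, up to nilpotents. For every reductive group of semisimple rank one whose isotropic factor is not $\mathrm{PGL}_2(\Qp)$, and for every $p$, we show that the categories of admissible mod $p$, $p$-power torsion and unitary Banach representations with fixed central character have only scalars in their centers.
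\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Qp$ with residue field of cardinality $q$. Let $G=\mathbf G(F)$ for a connected reductive group $\mathbf G$, and let $Z$ be the center of $G$. Let $E$ be another finite extension of $\Qp$, with ring of integers $\cO$ and residue field $k$. The \emph{center} of an additive category is the endomorphism ring of its identity functor. For smooth complex representations of $G$ it was computed by Bernstein \cite{Ber}, and it is large enough to separate cuspidal supports.

Over $k$ the opposite happens. Ardakov and Schneider \cite{AS1} proved that the center of the category of all smooth $k$-representations of $G$ is a completion of $k[Z]$. See also Dotto \cite{Dot}, and Schneider and Sorensen \cite{SSo} for the compact objects of the derived category. The theorem of \cite{AS1} does not distinguish $\GL_2(\Qp)$ from other groups, and for this group a rich center reappears on \emph{admissible} representations. By work of Pa\v{s}k\=unas \cite{Pa2} and Pa\v{s}k\=unas--Tung \cite{PT}, the locally admissible category with fixed central character splits into blocks indexed by semisimple mod $p$ Galois representations, and the center of a block is essentially a pseudo-deformation ring. The localisation theories of \cite{DEG} and \cite{AS2} spread this picture over a chain of projective lines. One would like to know whether admissibility restores the center for other groups as well. We show that it does not, in the following two situations. Here $r$ denotes the semisimple $F$-rank of $\mathbf G$.

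\begin{itemize}
\item[\textbf{(A)}] $r=1$, and the unipotent radical of a minimal parabolic subgroup of $G$ has dimension at least $2$ over $\Qp$.
\item[\textbf{(B)}] $r\geq 2$, the group $\mathbf G$ is split with simple adjoint group, $q\geq q_0(r)$, and either $F\neq\Qp$ or $r\geq 159$.
\end{itemize}

The constant $q_0(r)$ depends only on $r$. In rank one, (A) excludes only the groups whose isotropic adjoint factor is $\mathrm{PGL}_2$ over $\Qp$. It covers $\GL_2(F)$ and $\mathrm{SL}_2(F)$ for $F\neq\Qp$, $\GL_2$ over a noncommutative division algebra, and $\mathrm U(2,1)$ over any $F$.

Fix a continuous character $\zeta:Z\to k^\times$, and let $\Mod_\zeta(G)$ be the category of smooth $k$-representations with central character $\zeta$. Let $D^b_{\mathrm{adm}}$ be the full subcategory of its bounded derived category formed by the complexes with admissible cohomology. We call a representation \emph{locally injective} if it is injective in $\Mod_\zeta(H)$ for every open subgroup $H\supseteq Z$ with $H/Z$ compact.

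\begin{theorem}\label{thm:IntroAny}
Assume \textup{(A)} or \textup{(B)}.
\begin{enumerate}
\item Let $V,V'\in\Mod_\zeta(G)$ be admissible. Suppose that $V$ has the maximal Gelfand--Kirillov dimension $\dim_{\Qp}G/Z$ and that $V'$ is nonzero and locally injective. Then $\Ext^r_{\Mod_\zeta(G)}(V,V')$ is infinite dimensional.
\item Let $z$ be an element of the center of $D^b_{\mathrm{adm}}$ which commutes with the shift. Then there is a $\lambda\in k$ such that $z-\lambda$ is nilpotent on every locally injective admissible representation, and hence on all subquotients of these.
\end{enumerate}
\end{theorem}

A nonzero locally injective admissible representation has maximal Gelfand--Kirillov dimension. The basic examples are spaces of automorphic forms.

\begin{corollary}
Assume \textup{(A)} or \textup{(B)}. Let $\Gamma,\Gamma'$ be torsion-free cocompact lattices in $G/Z$, and let $V$ and $V'$ be nonzero direct summands of $C^\infty(\Gamma\backslash G/Z,k)$ and $C^\infty(\Gamma'\backslash G/Z,k)$. Then $\Ext^r_{\Mod_1(G)}(V,V')$ is infinite dimensional.
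\end{corollary}

For arithmetic lattices this applies to the localisations of completed cohomology at any two maximal ideals of the Hecke algebras, however unrelated their Galois representations are. So no decomposition of $D^b_{\mathrm{adm}}$ separates these localisations. In rank one we determine the center of the abelian category completely, also in characteristic zero.

\begin{theorem}\label{thm:IntroOne}
Assume \textup{(A)}, and fix a continuous central character, with values in $k^\times$ for \textup{(1)} and in $\cO^\times$ for \textup{(2)} and \textup{(3)}. Then the center of the category of
\begin{enumerate}
\item admissible, or locally admissible, smooth $k$-representations of $G$ is $k$;
\item admissible, or locally admissible, smooth representations of $G$ on torsion $\cO$-modules is $\cO$;
\item admissible unitary $E$-Banach space representations of $G$ is $E$.
\end{enumerate}
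\end{theorem}

In higher rank our results are less complete. We do not determine the center of the abelian category. We also do not know whether Thm.\ \ref{thm:IntroAny} holds for small $q$, or for groups such as $\GL_3(\Qp)$. The bound $159$ has not been optimised.

The paper is organised as follows. In \S\ref{sec:center} we pass to dual modules and express extensions by equivariant cochains on the building, in the manner of Schneider and Stuhler \cite{SSt}. In \S\ref{sec:rings} we attach a filtration of the completed group ring to each norm on the Lie algebra. In \S\ref{sec:top} we use these filtrations to count cochains and coboundaries of top degree. This is an argument of Golod--Shafarevich type, and its outcome is a ratio $\gamma$ of volumes of polytopes. Euler characteristics of a different kind were used by Schraen \cite{Sch} and Wu \cite{Wu} to show that supersingular representations of $\GL_2(F)$, $F\neq\Qp$, are not finitely presented. In \S\ref{sec:endo} we deduce both theorems from the inequality $\gamma<1$. The triviality of the center of a completed group ring, which underlies \cite{AS1}, is used here too. Finally, in \S\ref{sec:volumes} we verify that $\gamma<1$ in the cases (A) and (B). For $\GL_2(\Qp)$ the same calculation gives exactly $\gamma=1$.

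\section{Notation}

Throughout, the adjoint group of $\mathbf G$ has exactly one isotropic $F$-simple factor. The reduced building $\cB$ is then a contractible simplicial complex of dimension $r$. We fix a chamber $C$ with panels $\sigma_0,\dots,\sigma_r$. The stabiliser of a simplex $\tau$ is $G_\tau$, and $\epsilon_\tau$ is its orientation character. The group $G$ is transitive on chambers, and $G_{\sigma_i}$ is transitive on the chambers containing $\sigma_i$, whose number we denote by $q_i+1$. Let $\Op(G)$ be the set of open subgroups $H\supseteq Z$ with $H/Z$ compact. We write $|H|$ for the volume of the image of a subgroup $H$ under a fixed Haar measure on $G/Z$.

Let $\fg$ be the Lie algebra of the derived group, viewed over $\Qp$, and put $d:=\dim\fg$. A \emph{small subgroup} is a uniform pro-$p$ group $U=\exp(L)$ for a lattice $L\subseteq\fg$ (cf.\ \cite{DDMS}). Then $U\cap Z=1$ and $UZ$ is open. By \cite{AS1} Thm.\ 6.13 the centraliser of $U$ in $G$ is $Z$.

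The letter $A$ stands for either $k$ or $\cO$, and $K$ for its field of fractions. If $A=\cO$ then $\varpi$ is a uniformiser and $D:=d+1$. If $A=k$ then $D:=d$, and $\varpi$ is to be omitted from all formulas. We fix a continuous character $\zeta:Z\to A^\times$. Lengths are taken over $A$.

\section{The center of the admissible category}\label{sec:center}

Let $\cM$ be the category of compact $A$-modules with a continuous $G$-action, on which $Z$ acts through $\zeta^{-1}$, and which are finitely generated over $A[[U]]$ for one, hence every, small subgroup $U$. It is abelian and noetherian. Pontryagin duality is an anti-equivalence between $\cM$ and the category of admissible smooth representations with central character $\zeta$ (\cite{Eme} \S2.2). Let $\cM_K$ be obtained from $\cM$ by tensoring the groups of morphisms with $K$. For $A=\cO$ it is anti-equivalent to the category of admissible unitary Banach space representations with central character $\zeta$ (\cite{ST} Thm.\ 3.5).

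For $H\in\Op(G)$ choose a small subgroup $U$ which is normal in $H$, and put
\[ \Lambda(H):=A[[U]]\otimes_{A[U]}A[H]\big/\big(g-\zeta(g)^{-1}:g\in Z\big).\]
This ring is a crossed product of $A[[U]]$ with the finite group $H/UZ$, and it does not depend on $U$. Every object of $\cM$ is a finitely generated $\Lambda(H)$-module. We call the object \emph{locally projective} if it is projective over each $\Lambda(H)$.

For $M,N\in\cM$ let $C^\bullet(M,N)$ be the complex of $G$-equivariant oriented cochains on $\cB$ with values in the continuous $A$-linear maps $M\to N$. Thus
\[ C^j(M,N)=\bigoplus_{\tau}\Hom_{\Lambda(G_\tau)}(M\otimes\epsilon_\tau,N),\]
where $\tau$ runs over representatives of the orbits of $j$-simplices. These groups are compact and the differential $\partial$ is continuous. We study the compact group
\[ H^r(M,N):=C^r(M,N)/\partial C^{r-1}(M,N),\]
and we put $H^r(M,N)_K:=H^r(M,N)\otimes_AK$. By Baire's theorem, a compact torsion $\cO$-module is killed by a power of $\varpi$. So a continuous $A$-linear map between groups $H^r$ which vanishes after tensoring with $K$ is killed by a nonzero element of $A$.

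\begin{lemma}\label{lem:Ext}
Let $A=k$, and let $V,V'$ be admissible with $V'$ locally injective. Then there is a natural isomorphism $\Ext^r_{\Mod_\zeta(G)}(V,V')\cong H^r(V'^\vee,V^\vee)$.
\end{lemma}
\begin{proof}
Tensoring the oriented chain complex of $\cB$ with $V$ gives a resolution of $V$ by finite sums of compact inductions $\ind_{G_\tau}^G(V\otimes\epsilon_\tau)$. By Frobenius reciprocity these are acyclic for $\Hom_G(-,V')$. Now dualise.
\end{proof}

\begin{lemma}\label{lem:Ext1}
Let $r=1$. For all $M,N\in\cM$ there is a natural injective map from $H^1(M,N)_K$ to $\Ext^1_{\cM_K}(M,N)$.
\end{lemma}
\begin{proof}
Let $c\in C^1(M,N)$. For vertices $x,y$ let $c(x,y)$ be the sum of $c$ along the path from $x$ to $y$. Fix a vertex $x_0$ and let $G$ act on $M_c:=N\oplus M$ by
\[ g(n,m):=(gn+c(x_0,gx_0)gm,\ gm).\]
This is an extension of $M$ by $N$ in $\cM$, additive in $c$ and natural in $M$ and $N$. If $m\mapsto(\varphi m,m)$ is an equivariant section, then $x\mapsto c(x_0,x)-\varphi$ is an equivariant $0$-cochain with coboundary $c$. If $M_c$ splits in $\cM_K$, then $M_{ac}$ splits in $\cM$ for some nonzero $a\in A$.
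\end{proof}

\begin{definition}
An element $z$ of the center of $\cM_K$ is \emph{balanced} if $z_M$ and $z_N$ induce the same endomorphism of $H^r(M,N)_K$, for every locally projective $M$ and every $N$.
\end{definition}

By Lemma \ref{lem:Ext}, each $z$ as in Thm.\ \ref{thm:IntroAny}(2) gives a balanced element. If $r=1$ then, by Lemma \ref{lem:Ext1}, every central element is balanced, and the condition even holds for arbitrary $M$.

The next lemma is a construction of Pa\v{s}k\=unas (\cite{Pa1}, \cite{BP} \S9).

\begin{lemma}\label{lem:enough}
If $r=1$ then every $M\in\cM$ is a quotient of a nonzero locally projective object.
\end{lemma}
\begin{proof}
Put $H_0:=G_{\sigma_0}$. Put $H_1:=G_C$ if $G$ inverts an edge, and $H_1:=G_{\sigma_1}$ otherwise. Then $G$ is the amalgam of $H_0$ and $H_1$ over $H:=H_0\cap H_1$, and each member of $\Op(G)$ is conjugate to a subgroup of $H_0$ or $H_1$. Choose surjections $P_i\to M$ from nonzero finite free $\Lambda(H_i)$-modules which have the same rank over $\Lambda(H)$. Over the semiperfect ring $\Lambda(H)$, each $P_i$ is the sum of a projective cover of $M$ and a module mapping to zero. The two complements are isomorphic by Krull--Schmidt. Hence there is a $\Lambda(H)$-isomorphism $P_0\cong P_1$ over $M$, and it glues the two actions to an action of $G$.
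\end{proof}

\section{Ranks and filtrations of completed group rings}\label{sec:rings}

For a small subgroup $U$ let $Q(U)$ be the skew field of fractions of the noetherian domain $A[[U]]$. The \emph{rank} of a finitely generated module $M$ is
\[ \rk M:=|U|\cdot\dim_{Q(U)}\big(Q(U)\otimes_{A[[U]]}M\big).\]
It does not change when $U$ shrinks, and $\rk\Lambda(H)=|H|$. Modules of rank zero are called torsion. A nonzero subobject of a locally projective object has positive rank. The classical ring of quotients $Q(H)$ of $\Lambda(H)$ is the crossed product of $Q(U)$ with $H/UZ$.

\begin{lemma}\label{lem:prime}
The center of $A[[U]]$ is $A$. For $H\in\Op(G)$ the artinian ring $Q(H)$ is simple.
\end{lemma}
\begin{proof}
The second assertion means that $\Lambda(H)$ is prime. Both assertions lift from $k$ to $\cO$, so let $A=k$. The first is then \cite{AS1} Prop.\ 6.6.

Let $\mathfrak a\neq0$ be an ideal of $Q(H)$. Take a nonzero $a\in\mathfrak a$ with minimal support in $H/UZ$, normalised to have coefficient $1$ at the identity. By minimality $a$ commutes with $Q(U)$, so each element of its support induces an inner automorphism of $Q(U)$. The graded ring of $k[[U]]$ for its maximal ideal is the commutative domain $\operatorname{Sym}(U/U^p\otimes k)$, so inner automorphisms act trivially on it. Hence $a\in Q(H')$, where $H'$ is the kernel of the action of $H$ on $U/U^p$.

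The group $H'/Z$ acts faithfully on $U$ and is therefore pro-$p$. As $\zeta$ has order prime to $p$, it extends to $H'$, and so $\Lambda(H')\cong k[[H'/Z]]$. A finite normal subgroup of $H'/Z$ centralises a small subgroup and is thus trivial. By \cite{AB} Thm.\ A, the completed group ring over $k$ of a compact $p$-adic analytic group without nontrivial finite normal subgroups is prime. Therefore $1\in\mathfrak a$.
\end{proof}

A \emph{weight} on $\fg$ is the reciprocal of a norm. So it is a function $\delta:\fg\setminus\{0\}\to\RR_{>0}$, extended by $\delta(0)=\infty$, with
\[ \delta(X+Y)\geq\min(\delta(X),\delta(Y))\quad\text{and}\quad\delta(aX)=|a|_p^{-1}\delta(X).\]
A basis $(X_j)$ is \emph{orthogonal} if $\delta(\sum a_jX_j)=\min\delta(a_jX_j)$.

Let $U=\exp(L)$ be small, where $L$ has a $\delta$-orthogonal basis $X_1,\dots,X_d$, and put $b_j:=\exp(X_j)-1$. Every element of $A[[U]]$ is uniquely a series $\sum a_\alpha b_1^{\alpha_1}\cdots b_d^{\alpha_d}$. Give $b_j$ the degree $\delta(X_j)$, and give $\varpi$ a degree $w>\max\delta(X_j)$. Let $F_\delta^nA[[U]]$ be the closed span of the monomials $\varpi^{\alpha_0}b_1^{\alpha_1}\cdots b_d^{\alpha_d}$ of degree $\geq n$. These are variants of Lazard's filtrations \cite{Laz}. The point of our choice of degrees is that they are compatible with passing to open subgroups.

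\begin{lemma}\label{lem:filt}
After replacing $L$ by $p^sL$ for any large $s$, the following hold for all $w$ as above.
\begin{enumerate}
\item $F_\delta^\bullet$ is a ring filtration, and $\gr A[[U]]$ is the polynomial ring over $k$ in the symbols of $\varpi,b_1,\dots,b_d$.
\item $F_\delta^\bullet$ does not depend on the orthogonal basis of $L$.
\item Let $U'=\exp(L')$, where $L'\subseteq L$ has the basis $p^{a_j}X_j$ and also satisfies \textup{(1)}, for the same $w$. Then there is a constant $c$ with $F_\delta^{n+c}A[[U]]\subseteq F_\delta^nA[[U']]\cdot A[[U]]$ for all $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\delta_-$ and $\delta_+$ be the least and the greatest of the $\delta(X_j)$. Their ratio does not depend on $s$. Fix $l$ with $l\delta_->2\delta_+$. For large $s$ the Campbell--Hausdorff formula shows that $\exp:L\to U/U^{p^l}$ is a homomorphism.

Let $\tilde F^n$ be the closed span of all words of degree $\geq n$ in $\varpi$ and the $b_j$. This is a ring filtration. We have $p\in\tilde F^{\delta_-}$ and $g-1\in\tilde F^{\delta_-}$ for $g\in U$, hence $g^{p^l}-1\in\tilde F^{l\delta_-}$. So the symbols of the $b_j$ commute, and the graded ring is spanned by ordered monomials. By completeness $\tilde F^n=F^n_\delta$. This proves (1).

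Let $X=\sum a_jX_j\in L\setminus pL$, so that $\delta(X)\leq\delta_+<w$. Modulo $p$, the element $\exp(a_jX_j)-1$ is divisible by $b_j^{1/|a_j|_p}$. It therefore lies in $F_\delta^{\delta(X)}$. Since $\exp(X)\equiv\prod\exp(a_jX_j)$ modulo $U^{p^l}$, we get $\exp(X)-1\in F_\delta^{\delta(X)}$. This implies (2).

In (3) we have $w>p^{a_j}\delta(X_j)$, so the symbol of $\exp(p^{a_j}X_j)-1$ is that of $b_j^{p^{a_j}}$. Hence $\gr A[[U]]$ is generated over $\gr A[[U']]$ by finitely many monomials. Let $c$ bound their degrees and use completeness.
\end{proof}

\begin{lemma}\label{lem:eigen}
Let $U$ be as in Lemma \ref{lem:filt}, and let $y$ be an endomorphism of a finitely generated $A[[U]]$-module $M$. View $Q(U)\otimes M$ as a $Q(U)[T]$-module via $y$, and suppose that it has a nonzero quotient which is not faithful. Then $\rk M/P(y)M>0$ for some $P\in A[T]$ which is irreducible over $K$.
\end{lemma}
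\begin{proof}
Write $\Lambda:=A[[U]]$ and $Q:=Q(U)$, and let $\mathfrak c$ be the center of $Q$. There is a simple quotient $N$ of $Q\otimes M$ whose annihilator is generated by a monic irreducible $P\in\mathfrak c[T]$. It suffices to show that $P\in A[T]$.

The image $N_0$ of $M$ in $N$ is a $\Lambda[T]$-module which is finite over $\Lambda$. Its annihilator in $Q[T]/(P)$ is a left ideal stable under right multiplication by $\Lambda[T]$. Being finite dimensional over $Q$, it is two-sided, and hence zero. So the image of $\Lambda[T]$ in $Q[T]/(P)$ embeds in a finite power of $N_0$ and is finite over $\Lambda$. Let $\mathfrak c'$ be a splitting field of $P$. It follows that the subring of $Q\otimes_{\mathfrak c}\mathfrak c'$ generated by $\Lambda$ and the roots of $P$ is finite over $\Lambda$. Hence so is the subring $\Lambda'\subseteq Q$ generated by $\Lambda$ and the coefficients of $P$.

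Choose $0\neq s\in\Lambda$ with $\Lambda's\subseteq\Lambda$. The filtration of $\Lambda$ comes from a valuation, which extends to $Q$. Then $\gr\Lambda'$ is a ring between $\gr\Lambda$ and $\gr\Lambda\cdot(\gr s)^{-1}$. As $\gr\Lambda$ is a polynomial ring, $\gr\Lambda'=\gr\Lambda$. By completeness $\Lambda'=\Lambda$. So the coefficients of $P$ lie in $\Lambda\cap\mathfrak c$, which is $A$ by Lemma \ref{lem:prime}.
\end{proof}

\section{The top cohomology of the building}\label{sec:top}

\begin{definition}
A \emph{weight system} assigns to each panel $\sigma$ of $\cB$ a nonempty finite set $\cW_\sigma$ of weights, $G$-equivariantly, such that the members of $\cW_C:=\bigcup_i\cW_{\sigma_i}$ have a common orthogonal basis $X_1,\dots,X_d$. For $\tau\in\{C,\sigma_0,\dots,\sigma_r\}$ put
\[ v_\tau:=\int_{\RR_{\geq0}^d}\exp\Big(-\max_{\delta\in\cW_\tau}\sum_j\delta(X_j)\xi_j\Big)\,d\xi ,\qquad\text{and put}\qquad \gamma:=\frac1{v_C}\sum_{i=0}^r\frac{v_{\sigma_i}}{q_i+1}.\]
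\end{definition}

Note that $v_\tau=d!\vol(\Delta_\tau)$, where $\Delta_\tau$ is the polytope on which this maximum is at most $1$. Rescaling the coordinates $\xi_j$ does not change $\gamma$.

Fix a weight system. For large $s$ put $L_\tau:=\{X:\delta(X)\geq p^s\text{ for all }\delta\in\cW_\tau\}$. This lattice is spanned by multiples of the $X_j$, the group $U_\tau:=\exp(L_\tau)$ is normal in $G_\tau$, and $U_C\subseteq U_{\sigma_i}$. We choose $s$, and then one $w$, so large that Lemma \ref{lem:filt} applies to all these lattices and weights. Define
\[ J_\tau(n):=\sum_{\delta\in\cW_\tau}F^n_\delta A[[U_\tau]]\qquad\text{and}\qquad N_\tau[n]:=N/J_\tau(n)N .\]
By Lemma \ref{lem:filt}(2) these ideals are equivariant. In particular $N_\tau[n]$ is a $\Lambda(G_\tau)$-module whenever $N$ is. By Lemma \ref{lem:filt}(3) there is a $c$ such that
\begin{equation}\label{f:compare}
J_{\sigma_i}(n+c)N\subseteq J_C(n)N\qquad\text{for all $i$, $n$ and }N\in\cM.
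\end{equation}

The length of $A[[U_\tau]]/J_\tau(n)$ is the number of monomials which have degree $<n$ for every $\delta\in\cW_\tau$. For $A=k$ this counts the points in $n\Delta_\tau$ of a lattice whose covolume is proportional to $|U_\tau|^{-1}$. For $A=\cO$ one sums such counts over the exponent of $\varpi$. In both cases
\begin{equation}\label{f:count}
\len A[[U_\tau]]/J_\tau(n)=(\kappa\,|U_\tau|\,v_\tau+o(1))\,n^D
\end{equation}
with $\kappa>0$ independent of $\tau$. We put $\kappa_\tau:=\kappa v_\tau/|G_\tau|$.

\begin{lemma}\label{lem:lengths}
Let $f:M'\to M$ be a map of finitely generated modules over $\Lambda:=\Lambda(G_\tau)$, and let $N$ be another such module.
\begin{enumerate}
\item $\len N_\tau[n]=(\kappa v_\tau\rk N+o(1))n^D$.
\item $\len\Hom_\Lambda(M,N_\tau[n])\leq(\kappa_\tau\rk M\rk N+o(1))n^D$.
\item The image of $\Hom_\Lambda(M,N)\to\Hom_\Lambda(M',N_\tau[n])$ has length $\geq(\kappa_\tau\rk f(M')\rk N+o(1))n^D$.
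\end{enumerate}
\end{lemma}
\begin{proof}
Let $T$ be a finitely generated torsion $A[[U_\tau]]$-module. Then $\gr T$ is a torsion module over a polynomial ring in $D$ variables, so $T/J_\tau(n)T$ has length $O(n^{D-1})$. Between $N$ and a free $A[[U_\tau]]$-module of the same rank there are maps in both directions with torsion cokernels. So (1) follows from \eqref{f:count}. The same estimate for right modules shows that $T\otimes N_\tau[n]$ has length $O(n^{D-1})$ if $T$ is a finitely generated torsion right module.

For (2) and (3) we may replace $f$ by a sum of copies of itself. By Lemma \ref{lem:prime} we may then assume that $Q(G_\tau)\otimes M$ and $Q(G_\tau)\otimes f(M')$ are free, on $a=\rk M/|G_\tau|$ and $a'=\rk f(M')/|G_\tau|$ generators.

Choose $\Lambda^a\to M$ with torsion cokernel, and choose finitely many generators of the cokernel, killed by nonzero elements $s_j\in A[[U_\tau]]$. The kernel of $\Hom_\Lambda(M,N_\tau[n])\to N_\tau[n]^a$ embeds in the sum of the kernels of the $s_j$ on $N_\tau[n]$. These have the same lengths as the cokernels, namely $O(n^{D-1})$. This proves (2).

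After clearing denominators we find maps $\Lambda^{a'}\to M'\xrightarrow{f}M\to\Lambda^{a'}$ whose composite $s$ is invertible over $Q(G_\tau)$. The image in (3) has the image of $s^*$ on $\Hom_\Lambda(\Lambda^{a'},N_\tau[n])=N_\tau[n]^{a'}$ as a subquotient. The cokernel of $s^*$ is $T\otimes_\Lambda N_\tau[n]$ for a torsion right module $T$. This proves (3).
\end{proof}

For $M,N\in\cM$ we write $Y_n(M,N):=\Hom_{\Lambda(G_C)}(M\otimes\epsilon_C,N_C[n])$. Evaluation at $C$ gives a map $C^r(M,N)\to Y_n(M,N)$.

\begin{proposition}\label{prop:boundary}
The image of $\partial C^{r-1}(M,N)$ in $Y_n(M,N)$ has length at most
\[ (\gamma\,\kappa_C\rk M\rk N+o(1))\,n^D.\]
\end{proposition}
\begin{proof}
Let $\sigma$ run over those $\sigma_i$ which form a set of representatives for the orbits of panels. Suppose that $\varphi\in C^{r-1}(M,N)$ satisfies $\varphi(\sigma)M\subseteq J_\sigma(n+c)N$ for all these $\sigma$. By equivariance the same holds for every $\sigma_i$. By \eqref{f:compare}, $\partial\varphi$ then maps to zero in $Y_n(M,N)$. So the image in question is a subquotient of
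\[ \bigoplus_\sigma\Hom_{\Lambda(G_\sigma)}(M\otimes\epsilon_\sigma,N_\sigma[n+c]).\]
By Lemma \ref{lem:lengths}(2) it remains to see that $\sum_\sigma\kappa_\sigma=\gamma\kappa_C$. For $\sigma=\sigma_i$ we have $[G_\sigma:G_\sigma\cap G_C]=q_i+1$, and exactly $[G_C:G_\sigma\cap G_C]$ panels of $C$ lie in the orbit of $\sigma$. Hence
\[ \sum_\sigma\frac{v_\sigma}{|G_\sigma|}=\frac1{|G_C|}\sum_{i=0}^r\frac{v_{\sigma_i}}{q_i+1}. \qedhere\]
\end{proof}

\begin{corollary}\label{cor:key}
Let $f:M'\to M$ be a map in $\cM_K$, and let $\rk N>0$.
\begin{enumerate}
\item If $f^*:H^r(M,N)_K\to H^r(M',N)_K$ is zero, then $\rk f(M')\leq\gamma\rk M'$.
\item If $\gamma<1$ and $\rk M>0$, then $H^r(M,N)$ is infinite and $H^r(M,N)_K\neq0$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1) we may scale $f$ so that it lies in $\cM$ and $C^r(M,N)\circ f\subseteq\partial C^{r-1}(M',N)$. Now compare the images in $Y_n(M',N)$, using Lemma \ref{lem:lengths}(3) and Prop.\ \ref{prop:boundary}. For $f=\mathrm{id}$ the same comparison gives a quotient of $H^r(M,N)$ of length at least $((1-\gamma)\kappa_C\rk M\rk N+o(1))n^D$. Together with (1) this proves (2).
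\end{proof}

\section{Central endomorphisms}\label{sec:endo}

In this section we assume that there is a weight system with $\gamma<1$. The first step is to show that a central element has an eigenvalue. The idea is that its centraliser fills a positive proportion of $Y_n$, which is impossible for a transcendental element.

\begin{proposition}\label{prop:algebraic}
Let $M\neq0$ be locally projective, and let $y\in\End_\cM(M)$ satisfy $y_*=y^*$ on $H^r(M,M)$. Then $\rk M/P(y)M>0$ for some $P\in A[T]$ which is irreducible over $K$.
\end{proposition}
\begin{proof}
Since $M$ is projective over $\Lambda(G_C)$, the map $C^r(M,M)\to Y_n:=Y_n(M,M)$ is surjective. So the image of $u\mapsto yu-uy$ on $Y_n$ lies in the image of the coboundaries. Let $Y_n'$ be the kernel of this map. By Prop.\ \ref{prop:boundary} and Lemma \ref{lem:lengths},
\begin{equation}\label{f:centraliser}
\len Y'_n\geq(1-\gamma-o(1))\len Y_n ,
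\end{equation}
and $\len Y_n$ has order of magnitude $n^D$.

The ring $R:=\End_{\Lambda(G_C)}(M)$ acts on $Y_n$ from the left. It is a prime noetherian ring whose classical ring of quotients is the simple artinian ring $\tilde R:=\End_{Q(G_C)}(Q(G_C)\otimes M)$. Let $\mathfrak c$ be the common center of $\tilde R$ and $Q(G_C)$.

Suppose that $P(y)$ is invertible in $\tilde R$ for every nonzero $P\in\mathfrak c[T]$. Then the simple noetherian ring $S:=\tilde R\otimes_{\mathfrak c}\mathfrak c(T)$ acts on $\tilde R$, with $T$ acting as right multiplication by $y$. The ring $S$ is not artinian. Otherwise it would embed in a finite power of the module $\tilde R$, whereas it has infinite length over $\tilde R$. Over a simple noetherian ring which is not artinian, every module of finite length is cyclic (\cite{MR} 5.7.3).

Fix $l>1/(1-\gamma)$ and a generator $(c_1,\dots,c_l)$ of the $S$-module $\tilde R^l$. The $\tilde R[T]$-submodule it generates has finite length over $\tilde R$, and each nonzero $P\in\mathfrak c[T]$ acts on it injectively, hence bijectively. So this submodule is all of $\tilde R^l$. After clearing denominators on the left we obtain $c_i,a_{j\nu}\in R$ and a regular element $s\in R$ with
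\[ \sum_\nu a_{j\nu}\,c_i\,y^\nu=\begin{cases}s&\text{if $i=j$,}\\0&\text{if $i\neq j$.}\end{cases}\]
If $u_1,\dots,u_l\in Y'_n$ satisfy $\sum_ic_iu_i=0$, then
\[ su_j=\sum_\nu a_{j\nu}\Big(\sum_ic_iu_i\Big)y^\nu=0\qquad\text{for all $j$}.\]
As $M/sM$ is torsion, the cokernel of $s$ on $M_C[n]$ has length $o(n^D)$. The same then holds for its kernel on $M_C[n]$, and so for its kernel on $Y_n$. Hence $l\cdot\len Y'_n\leq\len Y_n+o(n^D)$, which contradicts \eqref{f:centraliser}.

So some nonzero $P\in\mathfrak c[T]$ has nonzero cokernel on $Q(G_C)\otimes M$. This cokernel is a module over $Q(G_C)[T]/(P)$, a ring of finite dimension over $Q(U_C)$. It is therefore not faithful over $Q(U_C)[T]$, and Lemma \ref{lem:eigen} applies.
\end{proof}

\begin{theorem}\label{thm:nil}
Suppose that $\gamma<1$, and let $z$ be a balanced element of the center of $\cM_K$. Then there is a $\lambda\in K$ such that $z-\lambda$ is nilpotent on every locally projective object.
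\end{theorem}
\begin{proof}
We may assume that there is a locally projective $M_0\neq0$. Apply Prop.\ \ref{prop:algebraic} to a suitable nonzero multiple of $z_{M_0}$. We obtain an irreducible $P\in K[T]$ and an object $X$ of positive rank on which $z':=P(z)$ vanishes.

Let $M$ be locally projective. Since $z$ is balanced, $z'_M$ induces zero on $H^r(M,X)_K$. For any subobject $M'\subseteq M$, Cor.\ \ref{cor:key}(1) applied to $z':M'\to M$ gives $\rk z'M'\leq\gamma\rk M'$. So $\rk z'^nM\leq\gamma^n\rk M$ for all $n$. Ranks lie in a discrete set and $M$ is torsion-free, so $z'$ is nilpotent on $M$.

It remains to show that $P$ is linear. If not, extend scalars to a splitting field $K'$ of $P$. Since $P$ is irreducible and separable, each of its roots has a nonzero generalised eigenspace in $M_0\otimes K'$. Let $M_1,M_2$ be two of these. They have positive rank. The group $H^r(M_1,M_2)_{K'}$ is a direct summand of $H^r(M_0,M_0)\otimes_AK'$ on which $z_*-z^*$ is both zero and invertible. So it vanishes, contrary to Cor.\ \ref{cor:key}(2).
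\end{proof}

In rank one the classes in $H^1$ are extensions inside $\cM$, and this allows us to remove the nilpotents.

\begin{theorem}\label{thm:one}
Suppose that $r=1$ and $\gamma<1$. Then the center of $\cM_K$ is $K$, and the center of $\cM$ is $A$.
\end{theorem}
\begin{proof}
Let $z$ be in the center of $\cM_K$. By Lemma \ref{lem:enough} and Thm.\ \ref{thm:nil} we may subtract a scalar and assume that $z$ vanishes on an object $X$ of positive rank. As $\cM$ is noetherian, we may replace $X$ by a quotient all of whose proper quotients are torsion. Then every nonzero subobject of $X$ has the same rank as $X$. By Lemma \ref{lem:Ext1} and Cor.\ \ref{cor:key}(1),
\begin{equation}\label{f:rankbound}
\rk zM\leq\gamma\rk M\qquad\text{for all $M$}.
\end{equation}

Suppose that $\rk zM>0$ for some $M$. We apply Cor.\ \ref{cor:key}(1) to the inclusion $zM\to M$. Since $\gamma<1$, there is an extension
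\[ 0\to X\to M_1\to M\to0\]
whose pullback to $zM$ does not split in $\cM_K$. The subobject $zM_1$ maps onto $zM$, so it must meet $X$. Therefore
\[ \rk zM_1=\rk zM+\rk X\qquad\text{and}\qquad\rk M_1=\rk M+\rk X .\]
Repeating the construction gives objects $M_n$ with $\rk zM_n/\rk M_n\to1$. This contradicts \eqref{f:rankbound}.

So $\rk zM=0$ for all $M$. Then $z$ vanishes on locally projective objects, and by Lemma \ref{lem:enough} it vanishes everywhere. Finally, an element of the center of $\cM$ acts on all locally projective objects by one scalar in $K$. This scalar lies in $A$, and we apply Lemma \ref{lem:enough} once more.
\end{proof}

\section{Volumes of polytopes}\label{sec:volumes}

We now construct weight systems with $\gamma<1$. Let $e$ be the ramification index of $F$, and normalise the valuation of $F$ to have value group $\mathbb Z$. Fix a maximal split torus whose apartment contains $C$, and write $\fg=\fg_0\oplus\bigoplus_\beta\fg_\beta$ for the root space decomposition.

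For $x\in\cB$ let $\dep_x$ be the depth function of the Moy--Prasad filtration \cite{MP}. If $\mathbf G$ is not split, we form it over a splitting field and restrict it to $\fg$. It is an additive norm which depends $G$-equivariantly on $x$. For $x$ in the apartment the root space decomposition is orthogonal, and $\dep_{x+v}=\dep_x+\beta(v)$ on $\fg_\beta$, including $\beta=0$.

Let $\phi:\RR\to\RR_{>0}$ be nondecreasing with $\phi(s+e)=p\phi(s)$. Then $\phi\circ\dep_x$ is a weight. As $x$ varies in the apartment, these weights have a common orthogonal basis made up of bases of the root spaces. Below, $\EE$ denotes expectation, a \emph{standard exponential} variable has density $e^{-\xi}$ on $\RR_{\geq0}$, and $|\xi|$ is the sum of the entries of a vector $\xi$.

\begin{lemma}\label{lem:crossing}
Let $m\geq2$ and $t_1,\dots,t_m>1$, and put $t:=\prod t_j$. Let $S,S'$ be independent copies of $\sum_j(1-t_j^{-1})\xi_j$, where the $\xi_j$ are independent standard exponential variables. Then
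\[ \EE\,e^{\min(S,S')}>\frac{2t}{t+1}.\]
\end{lemma}
\begin{proof}
Let $\Phi(u)$ be the probability that $S>u$, and put $\Psi(u):=e^{-ut/(t-1)}$. Then
\[ 1+\int_0^\infty e^u\Phi=\EE\,e^S=t=1+\int_0^\infty e^u\Psi,\]
\[ \EE\,e^{\min(S,S')}=1+\int_0^\infty e^u\Phi^2,\qquad\frac{2t}{t+1}=1+\int_0^\infty e^u\Psi^2 .\]
Convolutions and tails of log-concave densities are log-concave \cite{Pre}. So $\log(\Phi/\Psi)$ is concave, and it vanishes at $0$. It is not identically zero, since $\Phi'(0)=0$ for $m\geq2$. Hence $\Phi-\Psi$ changes sign once, from positive to negative, at some $u_0$. The function $\Theta:=\Phi+\Psi$ is strictly decreasing, so
\[ \int_0^\infty e^u(\Phi^2-\Psi^2)=\int_0^\infty e^u(\Phi-\Psi)(\Theta-\Theta(u_0))>0.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:A}
In case \textup{(A)} there is a weight system with $\gamma<1$.
\end{proposition}
\begin{proof}
The panels are now the vertices of a tree. Let $N$ be the unipotent radical of a minimal parabolic subgroup containing our torus, and let $m\geq2$ be its dimension over $\Qp$.

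\emph{Case 1: $q_0=q_1$.} Attach to each vertex $x$ the single weight $p^{\dep_x/e}$. The two weights of $C$ agree on $\fg_0$. They have ratios $t_1,\dots,t_m>1$ on a basis of $\operatorname{Lie}N$, for a suitable numbering of the vertices, and the inverse ratios on the opposite root spaces. A translation of the apartment by two edges therefore has modulus $\prod t_j^2$ on $N$. This modulus is also the index of the stabilisers in $N$ of two vertices at distance $2$ in the apartment, which is $q_0q_1$. So $\prod t_j=q_0$.

We rescale the coordinates and integrate out those of $\fg_0$. The two linear forms become
\[ \sum t_j^{-1}\xi_j+|\eta|\quad\text{and}\quad|\xi|+\sum t_j^{-1}\eta_j\qquad(\xi,\eta\in\RR^m_{\geq0}).\]
Then $v_{\sigma_0}=v_{\sigma_1}=q_0$ and $v_C=\EE\,e^{\min(S,S')}$. Lemma \ref{lem:crossing} says that $\gamma<1$.

\emph{Case 2: $q_0=p^a>q_1=p^b$.} Now $G$ preserves the types of vertices. For a simplex $\tau$ consider, in the Lie algebra of its parahoric group scheme, the preimage of the Lie algebra of the unipotent radical of the special fibre. Let $L^+_\tau$ be its intersection with $\fg$. By \cite{BT} \S4.6, the quotient $L_C^+/L^+_{\sigma_i}$ is the Lie algebra of the unipotent radical of a Borel subgroup in the reductive quotient at $\sigma_i$. It is elementary abelian of order $q_i$. The roots occurring in the two quotients have opposite signs, so $L^+_{\sigma_0}+L^+_{\sigma_1}=L_C^+$.

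Thus $L_C^+$ has a basis such that $L^+_{\sigma_0}$ arises by multiplying $a$ of its members by $p$, and $L^+_{\sigma_1}$ by multiplying $b$ other members by $p$. Attach to each vertex $x$ the weight $X\mapsto\max\{p^n:X\in p^nL_x^+\}$. Then $v_{\sigma_i}=q_i$, and
\[ v_C=v(a,b):=\EE\exp\big(c\min(|\xi|,|\eta|)\big),\qquad c:=1-1/p,\]
where $\xi$ and $\eta$ consist of $a$ and $b$ independent standard exponential variables. We must show that
\[ v(a,b)>\frac{p^a}{p^a+1}+\frac{p^b}{p^b+1}.\]
Put $\rho:=p/(p+1)$. Integrating the tails as in Lemma \ref{lem:crossing} gives
\[ v(a,1)=1+c(\rho+\dots+\rho^a),\qquad v(2,2)=1+c(\rho+2\rho^2+2\rho^3).\]
If $b\geq2$ then $v(a,b)\geq v(2,2)\geq56/27>2$. Let $b=1$. If $p\geq3$ then $c(1+\rho)\geq7/6$, and if $p=2$ then $c(1+\rho+\rho^2)=19/18$. So $v(a,1)>1+\rho$ unless $p=a=2$. In that case $v(2,1)=14/9>4/5+2/3$.
\end{proof}

\begin{remark}
For $\GL_2(\Qp)$ we are in Case 1 with $m=1$. Then $\Phi=\Psi$ in the proof of Lemma \ref{lem:crossing}, and $\gamma=1$.
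\end{remark}

From here on $\mathbf G$ is split, with simple adjoint group of rank $r\geq2$ and Coxeter number $h$. We put $m:=[F:\Qp]$. Then $q_i=q$ and $d=mr(h+1)$. For a root $\beta$ let $\psi_\beta$ be the affine root with gradient $\beta$ and $0<\psi_\beta<1$ on the interior of $C$. Thus $\psi_{-\beta}=1-\psi_\beta$. The space $\fg_\beta$ has an orthogonal basis containing $m/e$ vectors of depth $\psi_\beta(x)+j$ for each $j=0,\dots,e-1$.

When a panel $\sigma_i$ is fixed, $\alpha$ denotes the root for which $\psi_\alpha$ vanishes on $\sigma_i$, and $u_\beta:=\langle\beta,\alpha^\vee\rangle/2$.

\begin{proposition}\label{prop:B1}
If $m\geq2$, and $q$ is sufficiently large in terms of $m$ and the root system, then there is a weight system with $\gamma<1$.
\end{proposition}
\begin{proof}
Put $t:=p^{1/e}=q^{1/m}$. Let $\phi$ be the function which is affine between consecutive integers and has $\phi(j)=t^j$ for $j\in\mathbb Z$. Attach to each panel the weights $\phi\circ\dep_x$ of its vertices $x$. After rescaling the coordinates and integrating out those of $\fg_0$, the linear form attached to a vertex $x$ of $C$ is
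\[ \ell_t(x)=\sum_\beta\big(t^{-1}+(1-t^{-1})\psi_\beta(x)\big)\,|\xi_\beta|\qquad(\xi_\beta\in\RR^m_{\geq0}).\]
It decreases to $\ell(x):=\sum_\beta\psi_\beta(x)|\xi_\beta|$ as $t\to\infty$. Hence $v_C$ increases to $v:=\int\exp(-\max_x\ell(x))$.

Fix a panel $\sigma_i$, and let $\mu$ be the maximum of $\ell$ on its vertices. It does not involve $\xi_\alpha$. Let $v'_i$ be the integral of $e^{-\mu}$ over the remaining variables, which is finite. In $v_{\sigma_i}$ the variable $\xi_\alpha$ contributes the factor $t^m=q$, so $v_{\sigma_i}\leq qv'_i$. It therefore suffices to prove that
\begin{equation}\label{f:goal}
v>(r+1)\,v_i' .
\end{equation}

\emph{Step 1:} Let $x$ be the vertex of $C$ opposite to $\sigma_i$. Its orthogonal projection $x'=x-\psi_\alpha(x)\alpha^\vee/2$ lies in the closed panel, so $\ell(x')\leq\mu$. Put
\[ Y:=|\xi_{-\alpha}|\quad\text{and}\quad W:=-\sum_{\beta\neq\pm\alpha}u_\beta|\xi_\beta| .\]
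Then $\ell(x)-\ell(x')=\psi_\alpha(x)(|\xi_\alpha|-Y-W)$ with $0<\psi_\alpha(x)\leq1$. We integrate over $\xi_\alpha$ and take expectations for the probability density $e^{-\mu}/v_i'$. This gives $v/v_i'\geq\EE\,f(Y+W)$, where
\[ f(s):=\int_{\RR^m_{\geq0}}e^{-\max(0,|\xi|-s)}d\xi=\begin{cases}e^s&\text{if $s\leq0$,}\\ \sum_{j=0}^ms^j/j!&\text{if $s\geq0$.}\end{cases}\]
The function $f$ is convex. Since $m\geq2$, we have $f''\geq1$ on $\RR_{\geq0}$. Hence $f(Y+W)+f(Y-W)\geq2f(Y)+W^2/2$.

Let $\beta\mapsto\beta'$ be the reflection in $\alpha$. For $\beta\neq\pm\alpha$ we have $\psi_{\beta'}=\psi_\beta$ on $\sigma_i$ and $u_{\beta'}=-u_\beta$. So $\mu$ is unchanged when $\xi_\beta$ and $\xi_{\beta'}$ are interchanged, and $(Y,W)$ has the same law as $(Y,-W)$. Moreover $\psi_{-\alpha}=1$ on $\sigma_i$, so $Y$ is a sum of $m$ independent standard exponential variables. We obtain
\begin{equation}\label{f:jensen}
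v/v_i'\geq\EE(1+Y+Y^2/2)+\tfrac14\EE\,W^2\geq6+\tfrac14\EE\,W^2 .
\end{equation}

\emph{Step 2:} Let $\Sigma$ be the set of roots $\beta\neq\alpha$ with $u_\beta>0$. The interchanges above show that
\[ \EE\,W^2=\sum_{\beta\in\Sigma}u_\beta^2\;\EE(|\xi_\beta|-|\xi_{\beta'}|)^2 .\]
Fix $\beta\in\Sigma$ and put $n:=2m\geq4$. The density of $(\xi_\beta,\xi_{\beta'})\in\RR^n_{\geq0}$ is a nonincreasing function of the sum of the entries. So its law is a mixture, over a random $\lambda>0$, of the uniform laws on the simplices where this sum is at most $\lambda$. Consequently
\[ \EE(|\xi_\beta|-|\xi_{\beta'}|)^2=\frac{n\;\EE\,\lambda^2}{(n+1)(n+2)},\]
and the density at $0$ of a single entry of $\xi_\beta$ is $\pi_\beta:=\EE(n/\lambda)$. By Jensen's inequality $\EE\,\lambda^2\geq n^2/\pi_\beta^2$. Hence $\EE(|\xi_\beta|-|\xi_{\beta'}|)^2\geq\frac{32}{15}\pi_\beta^{-2}$.

On the other hand, $\pi_\beta$ is the expectation of the partial derivative of $\mu$ with respect to that entry. Thus $\pi_\beta=\EE\,\psi_\beta(x^*)$, where $x^*$ is the almost surely unique vertex of $\sigma_i$ at which $\ell$ is maximal. The involution $\beta\mapsto-\beta'$ preserves $\Sigma$, and $\pi_\beta+\pi_{-\beta'}=1$. So the average of $\pi_\beta^{-2}$ over $\Sigma$ is at least $4$.

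The roots not orthogonal to $\alpha$ span the reflection representation. Hence at least $r-1$ planes through $\alpha$ meet the root system in an irreducible system of rank two, and each such plane contains at least two members of $\Sigma$. So $|\Sigma|\geq2(r-1)$. As $u_\beta\geq1/2$ on $\Sigma$, we get $\EE\,W^2\geq\frac{64}{15}(r-1)$. Now \eqref{f:jensen} gives $v/v_i'\geq6+\frac{16}{15}(r-1)>r+1$, which is \eqref{f:goal}.
\end{proof}

The next estimate is uniform in $F$ and includes $F=\Qp$.

\begin{proposition}\label{prop:B2}
If $mh\geq27\log(2r+2)$ and $q\geq8(r+1)^3$, then there is a weight system with $\gamma<1$.
\end{proposition}
\begin{proof}
Put
\[ T:=\min(mh/9,\log q),\qquad\theta:=\frac T{mh}\leq\frac19,\qquad\eta:=\frac{2T}{3d}\leq\frac\theta3 .\]
By assumption $e^{T/3}\geq2(r+1)$. Define $\phi(s):=\exp(\theta hs)$ for $0<s\leq e$, and extend it by $\phi(s+e)=p\phi(s)$. It is nondecreasing because $T\leq\log q$.

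Let $x_C\in C$ be the point where all simple affine roots take the value $1/h$. It is fixed by $G_C$. Its orthogonal projection $x_i=x_C-\alpha^\vee/2h$ to the wall of $\sigma_i$ lies in the interior of $\sigma_i$. It is fixed by $G_{\sigma_i}$, because the pointwise stabiliser of $\sigma_i$ is transitive on the chambers containing $\sigma_i$. So we obtain a weight system by attaching to $\sigma_i$ the single weight $\delta_i:=\exp(-\eta)\cdot\phi\circ\dep_{x_i}$.

Rescale the coordinates so that $\phi\circ\dep_{x_C}$ gives the linear form $|\xi|$, and let $\Delta$ be the simplex $|\xi|\leq1$. For a basis vector $X_j\in\fg_\beta$ put $u_j:=u_\beta$, with $u_0=0$ on $\fg_0$, and put $y_j:=-\theta u_j-\eta$. The coefficient of $\xi_j$ in the form attached to $\delta_i$ is then $\exp(y_j)$, with one exception. For the $m/e$ basis vectors of depth $\psi_\alpha$, which vanishes at $x_i$, there is an additional factor $\exp(Te/m)/p\leq1$. Since $\sum u_j=0$, we get
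\begin{equation}\label{f:vol1}
\frac{\vol\Delta_{\sigma_i}}{q+1}=\frac q{q+1}\exp(d\eta-T)\vol\Delta<\exp(-T/3)\vol\Delta .
\end{equation}

The set $\Delta\setminus\Delta_{\sigma_i}$ lies in the cone $\sum(\exp(y_j)-1)\xi_j>0$. The proportion of $\Delta$ lying in a cone equals the probability of that cone for independent standard exponential variables $\xi_j$. By Markov's inequality,
\[ \frac{\vol(\Delta\setminus\Delta_{\sigma_i})}{\vol\Delta}\leq\EE\exp\Big(\sum_j(\exp(y_j)-1)\xi_j\Big)=\prod_j\frac1{2-\exp(y_j)} .\]
Here $y_j\leq1/6$, as $|u_j|\leq3/2$. The function $g(y):=-\log(2-\exp y)$ has $g(0)=0$, $g'(0)=1$ and increasing second derivative. So $(g(y)-y)/y^2$ is increasing, and its value at $1/6$ is less than $5/4$.

The sum $\sum_\beta\langle\beta,\alpha^\vee\rangle^2$ equals $4h^\vee$ times the squared length ratio of a long root to $\alpha$, where $h^\vee$ is the dual Coxeter number. In every type this is at most $8h$. Hence $\sum u_j^2\leq2mh$, and
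\[ \sum y_j=-\frac{2T}3,\qquad\sum y_j^2=\theta^2\sum u_j^2+d\eta^2\leq\frac{20}9\theta T\leq\frac{20}{81}T .\]
Therefore
\begin{equation}\label{f:vol2}
\vol(\Delta\setminus\Delta_{\sigma_i})\leq\exp\Big(-\frac{2T}3+\frac{25T}{81}\Big)\vol\Delta<\exp(-T/3)\vol\Delta .
\end{equation}
Since $\Delta_C=\bigcap_i\Delta_{\sigma_i}$, summing \eqref{f:vol2} over $i$ gives $\vol\Delta_C>\frac12\vol\Delta$. Summing \eqref{f:vol1} gives $\sum_i\vol\Delta_{\sigma_i}/(q+1)<\frac12\vol\Delta$. So $\gamma<1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:IntroAny} and \ref{thm:IntroOne}]
There is a weight system with $\gamma<1$. In case (A) this is Prop.\ \ref{prop:A}. In case (B) we take $q_0(r)\geq8(r+1)^3$, so that Prop.\ \ref{prop:B2} applies whenever $mh\geq27\log(2r+2)$. As $h\geq r+1$, this includes all $F$ if $r\geq159$. For a given $r$ only finitely many root systems and degrees $m\geq2$ remain, and we enlarge $q_0(r)$ so that Prop.\ \ref{prop:B1} applies to them.

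An admissible $k$-representation has Gelfand--Kirillov dimension $d$ exactly when its dual has positive rank. So Thm.\ \ref{thm:IntroAny}(1) follows from Lemma \ref{lem:Ext} and Cor.\ \ref{cor:key}(2). Thm.\ \ref{thm:IntroAny}(2) follows from Thm.\ \ref{thm:nil}. Thm.\ \ref{thm:IntroOne} is the dual of Thm.\ \ref{thm:one}, together with the fact that a locally admissible representation is the union of its admissible subrepresentations.
\end{proof}

\end{document}
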